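\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand\CC{\mathbb C}
\newcommand\RR{\mathbb R}
\newcommand\QQ{\mathbb Q}
\newcommand\ZZ{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\bT{\mathbf T}
\newcommand\bS{\mathbf S}
\newcommand\grt{\mathfrak t}
\newcommand\gra{\mathfrak a}
\newcommand\sH{\mathsf H}
\newcommand\se{\mathsf e}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cM{\mathcal M}
\newcommand\cO{\mathcal O}
\newcommand\cS{\mathcal S}
\newcommand\cV{\mathcal V}
\newcommand\cW{\mathcal W}
\newcommand\cZ{\mathcal Z}
\newcommand\hY{\widehat Y}
\newcommand\hT{\widehat{\mathbf T}}
\newcommand\tX{\widetilde X}
\newcommand\Mbar{\overline M}
\newcommand\vir{\mathrm{vir}}
\newcommand\reg{\mathrm{reg}}
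\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Proj{Proj}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Pic{Pic}

\begin{document}

\title[Semisimplicity of quantum cohomology]{Semisimplicity of the quantum cohomology of symplectic resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a conical symplectic resolution. We prove that the small
equivariant quantum cohomology of $X$ is generically semisimple. More
precisely, the quantum product is rational in the K\"ahler parameters
and invariant under flops, and for suitable equivariant parameters it
defines a commutative $C^*$-algebra at every regular point of the
compact K\"ahler torus. As a consequence, the Gromov--Witten classes of
$X$ are tautological in all genera. We assume neither a presentation of
$X$ as a quotient nor a torus action with isolated fixed points.
\end{abstract}

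\maketitle

\section{Introduction}

This paper concerns the structure of the quantum cohomology ring of an
arbitrary conical symplectic resolution. No formula for the quantum
product is available in this generality. We study the product instead
by continuing it to unitary values of the K\"ahler parameters, where
it is constrained by Hodge theory.

\subsection{Conical symplectic resolutions}

Let $(X,\omega)$ be a smooth connected algebraic symplectic variety of
dimension $2n$ such that
$$
X\to X_0=\Spec\CC[X]
$$
is projective and birational. We assume that $X$ has a
\emph{contracting} action of $\CC^*$. This means that $\CC[X]$ is
nonnegatively graded, with only constants in degree $0$, and that
$\omega$ has weight $w>0$. We exclude the trivial case $X=X_0$.

Let $\bT$ be a torus of automorphisms of $X$ which contains this action
and scales $\omega$, and which is maximal with these properties. Write
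$\grt$ for its Lie algebra, $\hbar\in\grt^*$ for the weight of
$\omega$, and $\gra=\ker\hbar$. Real and rational structures on $\grt$
refer to the cocharacter lattice. The equivariant cohomology
$$
\sH=H^*_{\bT}(X,\CC)
$$
is a free $\CC[\grt]$-module of rank $\chi(X)$. We denote by $\sH_x$
its fiber at $x\in\grt$, and by $(\cdot\,,\cdot)$ the Poincar\'e
pairing, defined by localization.

\subsection{Quantum multiplication}

Let $\Lambda$ be $H_2(X,\ZZ)$ modulo torsion and let
$T^\vee=\Hom(\Lambda,\CC^*)$ be the K\"ahler torus. The small quantum
product is the series
\begin{equation}\label{qprod}
(\gamma_1\circ_q\gamma_2,\gamma_3)=\sum_{\beta\in\Lambda}q^\beta\,
\langle\gamma_1,\gamma_2,\gamma_3\rangle^X_{0,3,\beta}.
\end{equation}
The evaluation maps are proper and $c_1(X)=0$. Hence the structure
constants are polynomial in $x$, and the product is graded with
$\deg q=0$.

Braverman, Maulik and Okounkov \cite{BMO} computed \eqref{qprod} for
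the Springer resolution. For general $X$ they expected the series to be
rational, and they expressed the hope that divisors generate the ring.
The related question of simplicity of the spectrum is prominent in
\cite{MO}. In the language of integrable systems, it is a form of
completeness of the Bethe ansatz. For the whole ring, the question is
whether $\sH_x$ splits into one-dimensional joint eigenspaces of the
operators of quantum multiplication.

\subsection{Main result}

\begin{thm}\label{main}
For every conical symplectic resolution $X$, the algebra
$(\sH,\circ_q)$ is generically semisimple. That is, the discriminant of
its trace form is a nonzero series.
\end{thm}

When $X^{\bT}$ is finite, this can be seen at $q=0$. In all other cases
the classical ring $\sH_x$ has nilpotents for every $x$, so that
semisimplicity is entirely due to rational curves. It can even happen
that $\bT$ is one-dimensional, as for the minimal resolutions of
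Kleinian singularities of types $D$ and $E$.

We deduce Theorem \ref{main} from two more precise statements.

\subsection{Analytic continuation}

\begin{thm}\label{rational}
The structure constants of \eqref{qprod} lie in
$\QQ[\grt]\otimes\QQ(T^\vee)$. If $X'$ is another symplectic resolution
of $X_0$, there is a graded isometry
$H^*_{\bT}(X)\to H^*_{\bT}(X')$ which identifies the two quantum
products as rational functions of $q$.
\end{thm}

The isometry, and the identification of the two K\"ahler tori, are
described in Section \ref{small}. We write $T^\vee_{\reg}$ for the
complement of the poles of the structure constants. A point
$q\in T^\vee$ is \emph{unitary} if $|q^\beta|=1$ for all $\beta$.

\subsection{Unitarity}

\begin{thm}\label{unitary}
There is a contracting rational cocharacter $\rho\in\grt$, with
$\hbar(\rho)=2$, such that the following holds. For every
$$
x\in\RR_{>0}\,\rho+i\,\gra_\RR
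$$
the space $\sH_x$ has an antilinear involution $\dagger$ such that
\begin{enumerate}
\item $(\gamma_1,\gamma_2^\dagger)$ is a positive definite Hermitian
form;
\item $(\gamma_1\circ_q\gamma_2)^\dagger=
\gamma_1^\dagger\circ_q\gamma_2^\dagger$ for every unitary
$q\in T^\vee_{\reg}$.
\end{enumerate}
Consequently, for all such $x$ and $q$, the algebra
$(\sH_x,\circ_q,\dagger)$ is the $C^*$-algebra of functions on a set of
$\chi(X)$ points, and $\int_X$ is a positive measure on this set.
\end{thm}

In particular, the spectrum of quantum cohomology is unramified over
the whole regular unitary locus. Taking $x=\rho$, we also see that
Theorem \ref{main} holds for the one-dimensional torus generated by
$\rho$.

\subsection{An example}

Let $X=T^*\PP^1$, and let $x$ generate the scaling of the fibers, so
that $\hbar(x)=1$. Let $D$ be the equivariant lift of $c_1(\cO(1))$
orthogonal to $1$. Then
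$$
(1,1)=2,\qquad (D,D)=-\tfrac12,\qquad
D\circ_qD=-\frac14-\frac{1+q}{1-q}\,D.
$$
At $q=0$ the element $D+\frac12$ is nilpotent. The involution is
$D^\dagger=-D$. It respects the product exactly when $(1+q)/(1-q)$ is
imaginary, that is, when $|q|=1$.

In general, the involution on $\sH_\rho$ is complex conjugation
composed with the sign $(-1)^j$ on primitive classes of degree $2j$.
Its positivity is an instance of the Hodge--Riemann relations. Its
multiplicativity comes from two isomorphisms between the quantum
cohomology of $X$ and that of its opposite flop. One of them is
provided by Theorem \ref{rational} and fixes $q$. The other is a
hyperk\"ahler rotation and inverts $q$.

\subsection{Higher genus}

Theorem \ref{main} places all conical symplectic resolutions within
the scope of Teleman's classification \cite{Te}.

\begin{cor}\label{taut}
For all $g$, $m$ and $\beta$ with $2g-2+m>0$, the $\bT$-equivariant
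Gromov--Witten classes of $X$ in $H^*(\Mbar_{g,m})\otimes\CC(\grt)$ are
tautological.
\end{cor}

\subsection{Related work}

Quantum multiplication by divisors has been computed for Hilbert
schemes of the plane \cite{OP}, cotangent bundles of flag varieties
\cite{BMO,Su}, hypertoric varieties \cite{MS}, Nakajima varieties
\cite{MO} and slices in affine Grassmannians \cite{Da}. In these cases
its rationality is read off from the answer. The general conjectures
are surveyed in \cite{Ok}. Invariance of quantum cohomology under
threefold flops and simple ordinary flops is proved in \cite{LR,LLW}.
Semisimplicity of the big quantum cohomology of flag varieties is the
subject of \cite{LLYZ}.

Several ideas below come from elsewhere. Deducing simplicity of a
spectrum from self-adjointness is the method of Mukhin, Tarasov and
Varchenko \cite{MTV} for the Gaudin model, where the positive form is
supplied by representation theory. Signs of equivariant intersection
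forms on cones are the theme of \cite{Wi}. Counts of sections go back
to Seidel \cite{Se}, and we use them in the form of the shift operators
of \cite{BMO,MO,Ir}. Obtaining transversality by regluing a complex
manifold along an annulus is a device of Pardon \cite{Pa}. The cone
$\hY$ of Section \ref{real} is a rank one version of the Hamiltonian
Cox space of Bellamy, Craw and Schedler, described in \cite{BG}.
Finally, we rely in an essential way on the recent theorem that every
symplectic singularity is a hyperk\"ahler cone. It is due to Xu and
Zhuang \cite{XZ} and Odaka \cite{Od}, following Namikawa and Odaka
\cite{NO}.

We do not locate the poles of the quantum product. Nor do we address
generation by divisors, or the conjectures of \cite{BMO} on monodromy.

\subsection{Organization of the paper}

Section \ref{deform} collects facts about deformations and flops.
Section \ref{GW} expresses the quantum product through counts of
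sections. In Section \ref{proofrat} we show that these counts are
Laurent polynomials, unchanged by flops, which proves Theorem
\ref{rational}. Section \ref{real} constructs the hyperk\"ahler
rotation. Section \ref{proofmain} contains the proofs of Theorems
\ref{unitary} and \ref{main} and of Corollary \ref{taut}.

\section{Deformations and flops}\label{deform}

\subsection{Leaves and cohomology}\label{leaves}

By \cite{Ka1}, the variety $X_0$ is a finite union of symplectic
leaves. If $S$ is a leaf of dimension $2m$, its symplectic form extends
to every resolution of $\overline S$, and the fibers of $X\to X_0$ over
$S$ have dimension at most $n-m$. In particular,
$\dim X\times_{X_0}X=2n$.

The rational cohomology of $X$ vanishes in odd degrees and in degrees
above $2n$. The group $H^{2j}(X)$ has Hodge type $(j,j)$, and
$\Pic X=H^2(X,\ZZ)$. See \cite{Ka2} and \cite[Section 2]{BPW}.

\subsection{The universal deformation}

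We use the following results of Namikawa \cite{Na1,Na2}; see also
\cite[Section 2]{BPW}. The universal deformation of $(X,\omega)$ and
its affinization form a $\bT$-equivariant diagram
$$
\tX\to\tX_0\to H^2(X,\CC),
$$
in which $\bT$ acts on the base through $\hbar$. The family $\tX$ is
topologically trivial, line bundles on $X$ extend uniquely to it, and
the first map is a simultaneous projective symplectic resolution. Away
from finitely many rational hyperplanes, the fibers of $\tX_0$ are
smooth.

Every chamber of the resulting real arrangement is the ample cone of a
simultaneous projective symplectic resolution $\tX'\to\tX_0$. Here
Picard groups are identified by strict transform. Every symplectic
resolution of $X_0$ is the central fiber of some $\tX'$.

\subsection{Small resolutions}\label{small}

Fix an ample line bundle $L$ on $X$ whose class lies on none of the
hyperplanes. Restriction to the line $\CC\,c_1(L)$ gives
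$$
Y\xrightarrow{\ \pi\ }Y_0\xrightarrow{\ b\ }\CC,\qquad \dim Y=2n+1,
$$
where $Y_0$ is normal and the function $b$ has weight $\hbar$. Put
$$
\Sigma=\operatorname{Sing}X_0,\qquad U=Y_0\setminus\Sigma.
$$
Then $\pi$ is an isomorphism over $U$, and it is a small map by Section
\ref{leaves}. In particular, $\pi^{-1}(\Sigma)$ has codimension at
least $2$.

Any $\tX'$ restricts to another small resolution $Y'\to Y_0$. We
identify the line bundles on $Y$ and $Y'$, and hence the K\"ahler tori,
by restriction to $U$. The closure of the diagonal of $U$ in
$Y\times Y'$ defines a graded map
$$
\Phi:H^*_{\bT}(Y)\to H^*_{\bT}(Y').
$$

\begin{lem}\label{Phi}
The map $\Phi$ is an isometry, whose inverse is the transposed
correspondence. In ordinary cohomology, $\Phi$ commutes with
restriction to the common fibers $b^{-1}(c)$, $c\ne0$.
\end{lem}

\begin{proof}
The composition of $\Phi$ with its transpose is a cycle of dimension
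$2n+1$ on $Y\times_{Y_0}Y$. This variety is the union of the diagonal
and $X\times_{X_0}X$, so the cycle is a multiple of the diagonal. The
multiple is $1$ because $\Phi$ is the identity over $U$. The same
applies to the other composition. The transpose is also the adjoint, so
$\Phi$ is an isometry. The last claim holds because
$b^{-1}(c)\subset U$.
\end{proof}

\section{Preliminaries on Gromov--Witten invariants}\label{GW}

\subsection{From $X$ to $Y$}

Restriction identifies $H^*_{\bT}(Y)$ with $\sH$, and
$(\cdot\,,\cdot)_X=\hbar\,(\cdot\,,\cdot)_Y$. In genus $0$, the virtual
class for $X$ is the Gysin pullback of the virtual class for $Y$ along
$\{b=0\}$. So the three-point invariants of $X$ and $Y$ differ by the
same factor $\hbar$, and the two quantum products coincide. We will
mostly work with $Y$.

\subsection{Counts of sections}

Fix $k>0$ and put $d=kw$. Let $E\to\PP^1$ be the bundle with fiber $Y$
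obtained from trivial bundles over $\{|\zeta|<2\}$ and
$\{|\zeta|>1/2\}$ by the gluing
\begin{equation}\label{glue}
y_\infty=\zeta^{-k}\cdot y_0,
\end{equation}
where the dot denotes the contracting action. A function of weight $j$
on $Y$ defines a map $E\to\cO(kj)$. The volume form
$db\wedge\omega^n$ shows that
\begin{equation}\label{det}
\det T_{E/\PP^1}\cong\cO((n+1)d).
\end{equation}
The torus $\bT$ acts on $E$ fiberwise. Its fixed stable maps lie in the
subbundle with compact fiber $\pi^{-1}(0)$, so the equivariant
invariants of $E$ are defined.

Choose equivariant line bundles $L_\nu$ on $Y$ which form a basis of
$\Pic Y$ modulo torsion. They induce line bundles on $E$, whose degrees
assign an element $\beta\in\Lambda$ to each curve in $E$.

Fix distinct points $p_1,p_2,p_3$ in the unit disc. Let $\Mbar_\beta$
be the space of $3$-pointed genus $0$ stable maps to $E$ which have
degree $1$ over $\PP^1$, have degree $\beta$, and send the $i$-th
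marking to the fiber over $p_i$. By \eqref{det}, its virtual dimension
is
$$
N=2n+1+(n+1)d,
$$
for every $\beta$. With $\iota:Y\to E$ the inclusion of a fiber, put
$$
\bS(\gamma_1,\gamma_2,\gamma_3)
=\sum_\beta q^\beta\int_{[\Mbar_\beta]^{\vir}}
\prod_i\operatorname{ev}_i^*\gamma_i
=\sum_\beta q^\beta
\langle\iota_*\gamma_1,\iota_*\gamma_2,\iota_*\gamma_3\rangle^E_\beta.
$$
This series has finitely many terms of $L$-degree below any given
bound. Series with this property, with coefficients in $\QQ(\grt)$,
form an integral domain.

\subsection{Shift operators}

The next lemma shows that $\bS$ determines the quantum product.

\begin{lem}\label{seidel}
The bilinear form $\eta(\gamma_1,\gamma_2)=\bS(\gamma_1,\gamma_2,1)$
has nonzero determinant, and
$$
\eta(\gamma_1\circ_q\gamma_2,\gamma_3)=\bS(\gamma_1,\gamma_2,\gamma_3).
$$
\end{lem}

\begin{proof}
By the divisor equation, $\eta$ is a two-point function. Place its
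insertions over $0$ and $\infty$, and refine it to a form $\eta_z$
which is also equivariant for the rotation of $\PP^1$, with parameter
$z$. The coefficients of $\eta_z$ are regular at $z=0$ and specialize
to those of $\eta$.

The form $\eta_z$ is the matrix of a shift operator. Virtual
localization gives
$$
\eta_z=\Psi_0\,\Delta\,\Psi_\infty,
$$
see \cite[Section 6]{BMO}, \cite[Chapter 8]{MO} or
\cite[Section 3]{Ir}. The matrices $\Psi_0$ and $\Psi_\infty$ count
curves in the two fixed fibers and have the form $1+O(q)$. The matrix
$\Delta$ counts constant sections and has one block for each component
$F$ of $Y^{\bT}$. That block is a monomial in $q$ times the Poincar\'e
pairing of $F$, twisted by a product of factors $(\alpha+jz)^{\pm1}$,
where $\alpha$ is an equivariant Chern root of the normal bundle of
$F$. These factors are invertible at $z=0$. So the lowest term of
$\det\eta_z$ remains nonzero at $z=0$.

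For the second claim, write the quantum product of $E$ as
$\circ_0+\circ_1+\cdots$, according to the degree over $\PP^1$. For
$\delta\in H^*_{\bT}(E)$ we have
$\iota_*\gamma\circ_0\delta=\iota_*(\gamma\circ_q\iota^*\delta)$. In
particular, $\iota_*\gamma\circ_0\iota_*\gamma'=0$. Since $\sH$ is
even, we may write $\gamma_2=\iota^*\delta$. Associativity gives
$$
(\iota_*\gamma_1\circ\delta,\ \iota_*\gamma_3\circ\iota_*1)=
(\iota_*\gamma_1\circ\iota_*\gamma_3,\ \delta\circ\iota_*1).
$$
In degree $1$ over $\PP^1$, the left side is
$\bS(\gamma_1\circ_q\gamma_2,\gamma_3,1)$ and the right side is
$\bS(\gamma_1,\gamma_3,\gamma_2)$.
\end{proof}

\section{Proof of Theorem \ref{rational}}\label{proofrat}

\subsection{Polynomiality}

Let $\bS'$ be the count of sections for $Y'$, defined using the same
$k$ and the same $L_\nu$.

\begin{prop}\label{poly}
If $d\ge2n$, then $\bS$ is a Laurent polynomial in $q$, and
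$$
\bS'(\Phi\gamma_1,\Phi\gamma_2,\Phi\gamma_3)=
\bS(\gamma_1,\gamma_2,\gamma_3).
$$
\end{prop}

Let us first deduce Theorem \ref{rational}. By Lemma \ref{seidel} and
Cramer's rule, the structure constants are rational functions of
$(x,q)$, and $\Phi$ identifies those of $Y$ with those of $Y'$. In a
homogeneous basis, each structure constant is also a polynomial in $x$
whose coefficients are series in $q$. Interpolation at general rational
points $x$ shows that these coefficients are rational functions of $q$.

To prove the proposition, we deform $E$ until only sections contained
in $U$ contribute. Such sections carry no bubbles and do not depend on
the resolution.

\subsection{Regluing by Hamiltonian flows}

Embed $Y_0$ equivariantly in a $\bT$-module $V$, with homogeneous
coordinates $f_i$ of weights $w_i>0$. Let $\xi_i$ be the Hamiltonian
vector field of $f_i$ along the fibers of $b$. It is defined on $Y_0$,
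$Y$ and $Y'$. Extend it to a homogeneous vector field on $V$. Also lift
it homogeneously to each $L_\nu$, which is possible because
$H^1(Y,\cO)=0$. These lifts extend from $U$ to $Y'$. For every leaf
$S\subset\Sigma$, choose a functorial resolution
$\widetilde S\to\overline S$. The fields $\xi_i$ and the action of
$\bT$ lift to $\widetilde S$.

Fix $\ell>4+\max_i kw_i$, and let $B$ be the $\bT$-module of
expressions
$$
h=\sum_i\sum_{|j|\le\ell}h_{ij}\,\zeta^jf_i,\qquad h_{ij}\in\CC.
$$
Put $e=\dim B$. Let $g_h^s$ be the flow of $\sum h_{ij}\zeta^j\xi_i$.
For small $h$, for $1/2<|\zeta|<2$ and for $0\le s\le1$, it is defined
near $0\in V$. By properness, it is then defined near the preimage of
$0$ in $Y$, $Y'$ and $\widetilde S$. Replace \eqref{glue} by
$$
y_\infty=\zeta^{-k}\cdot g^1_h(y_0).
$$
We obtain complex analytic families
$$
\cV,\quad\cE_0,\quad\cE,\quad\cE',\quad\cE_S
$$
over $\PP^1\times B$, with fibers $V$, $Y_0$, $Y$, $Y'$,
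$\widetilde S$. They are germs along the preimage of the zero section
$o$ at $h=0$. The maximal compact subgroup $\bT_c\subset\bT$ acts on
them. The flows preserve $b$, the Poisson bracket, the set $U$ and
every leaf. The bundles $L_\nu$ extend to $\cE$ and $\cE'$, where they
agree over $U$. In particular, $\cE$ and $\cE'$ are projective over
$\cE_0$.

Let $\cS$ be a small invariant neighborhood of $(0,o)$ in the Douady
space of pairs $(h,u)$, where $u$ is a section of
$\cE_{0,h}\to\PP^1$. Define
$$
\cZ=\{(h,u,y_1,y_2,y_3)\in\cS\times Y^3\ :\ \pi(y_i)=u(p_i)\}.
$$
Let $\cS^\circ\subset\cS$ consist of the sections which lie entirely in
$U$. It is the complement of a closed analytic subset, and we also
regard it as an open subset of $\cZ$.

\subsection{Transversality}

Let $\cF$ be $\cE$ or $\cE_S$. Denote by $\cS(\cF)$ the space of pairs
$(h,\tilde u)$, where $\tilde u$ is a section of $\cF_h$ whose image
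$u$ belongs to $\cS$ and meets $U$ or $S$, respectively. Every
$(h,u)\in\cS$ lifts to one of these spaces. Indeed, either $u$ meets
$U$, or $u$ lies in the closure of a leaf $S\subset\Sigma$ which it
meets. Let $T$ denote the pullback by $\tilde u$ of the vertical
tangent bundle of $\cF$.

\begin{lem}\label{transv}
After shrinking $\cS$, each space $\cS(\cF)$ is unobstructed, of
dimension $e+\chi(T)$ at $(h,\tilde u)$. Evaluation at $(p_1,p_2,p_3)$
is a submersion, and so is evaluation at any single point of $\PP^1$.
\end{lem}

\begin{proof}
Let $D$ be $p_1+p_2+p_3$ or a single point. We represent classes in
$H^1$ by cocycles on the circle $|\zeta|=3/2$ if
$D\subset\{|\zeta|\le1\}$, and on the circle $|\zeta|=2/3$ if
$D\subset\{|\zeta|\ge1\}$. Evaluation is taken in the chart on the side
of the circle containing $D$. It suffices to show that the derivative
of the gluing,
\begin{equation}\label{KS}
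B\to H^1(\PP^1,T(-D)),
\end{equation}
is surjective. We compare $T$ with a bundle that varies holomorphically
over all of $\cS$, namely
$$
\cW_u=u^*T^*_{\cV/\PP^1\times B}\otimes\cO(d).
$$

The gluing respects Poisson brackets up to the factor $\zeta^{d}$, so
$df_i\mapsto\xi_i$ defines a map $\cW_u\to T$. For $\cF=\cE_S$ this map
is generically surjective, because $S$ is a leaf. For $\cF=\cE$ it is
generically surjective onto the kernel of the surjection
$db:T\to\cO(d)$, and $H^1(\cO(d)(-D))=0$ because $d\ge2$. In both cases
$H^1(\cW_u(-D))\to H^1(T(-D))$ is surjective.

The derivative of $g^1_h$ in the direction $\dot h$, transported back
by $g^1_h$, is the Hamiltonian vector field of
$\int_0^1\dot h\circ g_h^s\,ds$. The differential of this function
lifts \eqref{KS} to a map
\begin{equation}\label{KS2}
B\to H^1(\PP^1,\cW_u(-D)),
\end{equation}
which depends holomorphically on $(h,u)$ and $D$. Its surjectivity is
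an open condition, and $D$ ranges over compact sets. So it is enough to
check surjectivity at $(0,o)$.

There $\cW_o=\bigoplus_i\cO(d-kw_i)$, and the cocycles are
$\zeta^jdf_i$ with $|j|\le\ell$. By Serre duality, a functional on the
$i$-th summand is a form $P(\zeta)\,d\zeta/Q(\zeta)$, where $Q$ is the
equation of $D\cap\CC$ and $P$ is a polynomial of degree at most
$kw_i+1$. If the functional kills our cocycles, the Laurent
coefficients of $P/Q$ on the circle vanish in degrees from $-\ell-1$ to
$\ell-1$. Multiplying by $Q$, which has degree at most $3$, we get
$P=0$.
\end{proof}

\subsection{Dimension count}

\begin{lem}\label{dim}
The space $\cS^\circ$ is unobstructed of dimension $N+e$, and
$$
\dim(\cZ\setminus\cS^\circ)<N+e.
$$
\end{lem}

\begin{proof}
By Lemma \ref{transv} and \eqref{det}, the space $\cS(\cE)$ is a
manifold of dimension $N+e$. It contains $\cS^\circ$ as an open subset.
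We cover $\cZ\setminus\cS^\circ$ by countably many holomorphic images
of spaces of smaller dimension. There are three cases.

Suppose that $u$ meets $U$ and that $u(p_i)\in\Sigma$ for some $i$. The
map
$$
\cS(\cE)\times Y^3\to(Y\times Y)^3,\qquad
(h,\tilde u,y)\mapsto(\tilde u(p_i),y_i)_{i=1,2,3},
$$
is a submersion. All three pairs lie in $Y\times_{Y_0}Y$, which has
dimension $\dim Y$. One of them lies in $X\times_{X_0}X$, which has
dimension $\dim Y-1$. So this locus has dimension at most $N+e-1$.

Suppose next that all $u(p_i)$ lie in $U$, but that $u$ meets $\Sigma$.
Then the $y_i$ are determined by $u$. The set $\pi^{-1}(\Sigma)$ has
codimension at least $2$ in $Y$. By Lemma \ref{transv}, so does its
preimage in $\cS(\cE)\times\PP^1$. Again the dimension is at most
$N+e-1$.

Suppose finally that $u$ lifts to $\cS(\cE_S)$, where
$\dim S=2m\le2n-2$. The symplectic form of $S$ extends to
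$\widetilde S$, and its $m$-th power gives a nonzero map
$\det T\to\cO(md)$. Hence $\chi(T)\le m(d+2)$. The fibers of
$\cZ\to\cS$ have dimension at most $3n$. So this locus has dimension at
most
$$
e+(n-1)(d+2)+3n=N+e-(2d-3n+3),
$$
which is less than $N+e$ because $d\ge2n$.
\end{proof}

\subsection{Proof of Proposition \ref{poly}}

Let $\cM_\beta$ be the analog of $\Mbar_\beta$ for the family
$\cE\to B$, restricted to maps whose image in $\cE_0$ belongs to $\cS$.
Since $\cE\to\cE_0$ is projective, the natural map $\cM_\beta\to\cZ$ is
proper. The usual obstruction theory relative to $B$ gives a virtual
class of dimension $N+e$. Here we apply the construction of \cite{BF}
to complex analytic stacks, with values in $\bT_c$-equivariant
Borel--Moore homology; compare \cite{Pa}. Let
$$
c_\beta\in H^{BM,\bT_c}_{2(N+e)}(\cZ)
$$
be the pushforward of this class.

By Lemma \ref{dim}, any class in this group is determined by its
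restriction to $\cS^\circ$. Every compact curve in $Y$ lies in
$\pi^{-1}(\Sigma)$, so a stable map over $\cS^\circ$ is just a section.
These sections are unobstructed. Therefore
\begin{equation}\label{restr}
c_\beta|_{\cS^\circ}=[\cS^\circ_\beta],
\end{equation}
where $\cS^\circ_\beta$ is the set of sections of degree $\beta$.

We may assume that $\cS$ meets only finitely many irreducible
components of the Douady space. In each of them, the sections contained
in $U$ form a connected set. So $c_\beta=0$ for all but finitely many
$\beta$.

Define $\cZ'$ and $c'_\beta$ in the same way for $Y'$. The right side
of \eqref{restr} is the same for $Y$ and $Y'$. Convolution with $\Phi$
in each of the three factors takes classes on $\cZ$ to classes on
$\cZ'$, and it is the identity over $\cS^\circ$. Lemma \ref{dim}
applied to $Y'$ now gives
\begin{equation}\label{cc}
c'_\beta=\Phi^{\otimes3}c_\beta.
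\end{equation}

It remains to recover $\bS$ from the classes $c_\beta$. The sections of
$\cV$ at $h=0$ form a $\bT$-module $W$ with no zero weights, and
$\Mbar_\beta\to W\times Y^3$ is proper. Let
$\epsilon_\beta\in H^*_{\bT}(W\times Y^3)=H^*_{\bT}(Y^3)$ be the
pushforward of $[\Mbar_\beta]^{\vir}$. Then
$$
\bS(\gamma_1,\gamma_2,\gamma_3)=\frac1{\operatorname{Euler}(W)}
\sum_\beta q^\beta\int_{Y^3}\epsilon_\beta\cdot
(\gamma_1\otimes\gamma_2\otimes\gamma_3).
$$
Replacing $W$ by a small invariant ball does not change the cohomology.
Over such a ball, $\epsilon_\beta$ is the image of the Gysin pullback
of $c_\beta$ to $h=0$, because virtual classes commute with base
change. Hence almost all $\epsilon_\beta$ vanish, and
$\epsilon'_\beta=\Phi^{\otimes3}\epsilon_\beta$ by \eqref{cc}. Since
$\Phi$ is an isometry, the proposition follows. \qed

\section{Hyperk\"ahler rotation}\label{real}

Let $Y^-\to Y_0$ be the small resolution on which $L^{-1}$ is ample,
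and write $Y^+=Y$. In this section we construct an antiholomorphic
isomorphism $Y^+\to Y^-$ which acts trivially on cohomology.

\subsection{A symplectic cone}

Linearize $L$ and put
$$
R=\bigoplus_{j\in\ZZ}R_j,\qquad R_j=H^0(Y^\pm,L^j),\qquad
\hY=\Spec R.
$$
After replacing $L$ by a power, $R_{\ge0}$ and $R_{\le0}$ are generated
over $R_0=\CC[Y_0]$ by $R_1$ and $R_{-1}$. So $\hY$ is a normal affine
variety of dimension $2n+2$. The grading defines an action of
$G=\CC^*$, and we put $\hT=\bT\times G$. The open set $\hY^\pm$ on
which $R_{\pm1}$ does not vanish is a principal $G$-bundle over
$Y^\pm$.

The family $Y$ is the twistor deformation of $X$ attached to $L$.
Therefore $\hY^+$ has a $G$-invariant symplectic form $\Omega$, whose
moment map is a nonzero multiple of $b$ and whose reductions are the
fibers of $Y$; see \cite[Section 2]{Ka2} and \cite{BPW}. These
conditions are preserved if we replace $\Omega$ by its component of
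weight $\hbar$, and we do so.

\begin{lem}\label{cone}
The variety $(\hY,\Omega)$ has symplectic singularities, and $\hT$
contains a contracting subgroup.
\end{lem}

\begin{proof}
The complement of the smooth set $\hY^+\cup\hY^-$ is $\hY^G$. It embeds
in $\Sigma$, and so has codimension at least $4$. The complement of
$\hY^+$ has codimension at least $2$, so $\Omega$ extends to a
symplectic form on the whole smooth locus. By Flenner's theorem
\cite{Fl}, a $2$-form on the smooth locus of a normal variety extends
to any resolution if the singular locus has codimension at least $4$.

Let $m_\pm$ be the lowest weight of the contracting $\CC^*$ in
$R_{\pm1}$. The homogeneous ideal $R_1R_{-1}\subset R_0$ is proper,
since otherwise the ample bundle $L$ would be pulled back from $Y_0$.
As $R$ is a domain, this gives $m_++m_->0$. After doubling the action
and twisting it by a cocharacter of $G$, we have $m_\pm>0$.
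\end{proof}

\subsection{The hyperk\"ahler metric}

We use the following theorem.

\begin{thm}[Xu--Zhuang, Odaka]\label{HK}
The formal neighborhood of any point of a variety with symplectic
singularities is symplectomorphic to that of the vertex in an affine
variety $C$, with a contracting $\CC^*$-action and a homogeneous
symplectic form $\Omega_C$, such that:
\begin{enumerate}
\item The smooth locus of $C$ has a K\"ahler metric for which
$\Omega_C$ is parallel, and for which a positive multiple $\se$ of the
generator of $\RR_{>0}\subset\CC^*$ satisfies
$\nabla\se=\mathrm{id}$.
\item The length $r=|\se|$ is bounded above and below by positive
continuous functions on $C\setminus0$ of the same homogeneity.
\item The identity component of the group of graded automorphisms of
$C$ is the complexification of a compact group of isometries.
\end{enumerate}
\end{thm}

The cone and its metric are provided by \cite[Corollary 1.4 and Section
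4]{Od}, which builds on \cite{XZ}. The symplectic forms can be matched
because a symplectic form on a germ is unique up to isomorphism
\cite{XZ}. The metric comes from a weak K\"ahler--Einstein metric on
the log Fano quotient of $C$. Statement (2) is the boundedness of its
potential, and (3) is the Matsushima theorem for such metrics
\cite[Section 5]{BBEGZ}.

\begin{lem}\label{metric}
The smooth locus of $\hY$ has a $\hT_c$-invariant hyperk\"ahler metric,
with complex structures $I,J,K$, such that $I$ is the given one and
$\Omega=\omega_J+i\omega_K$. There is a contracting rational
cocharacter $\hat\rho$ of $\hT$, with $\hbar(\hat\rho)=2$, whose real
vector field $\se$ satisfies $\nabla\se=\mathrm{id}$ and statement
\textup{(2)} above.
\end{lem}

\begin{proof}
Apply Theorem \ref{HK} at the vertex of $\hY$. The group of formal
automorphisms scaling $\Omega$ is an extension of a linear algebraic
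group by a pro-unipotent group, so its maximal tori are conjugate; see
\cite[Section 6]{XZ}. We may thus assume that $\hT$ and the group
$\CC^*$ of Theorem \ref{HK} lie in one torus $\mathbb T$. By Lemma
\ref{cone}, both $R$ and $\CC[C]$ equal the ring of $\mathbb T$-finite
elements of the completed local ring. Hence
$(\hY,\Omega)=(C,\Omega_C)$.

The torus $\mathbb T$ commutes with $G$ and scales $\Omega$, so it
scales $b$. It therefore acts on $Y$ and on $X$, scaling $\omega$. By
maximality of $\bT$, it acts on $X$ through $\bT$. A subtorus acting
trivially on $X$ fixes $\omega$, hence $b$, hence the normal bundle of
$X$ in $Y$. It then acts trivially on $Y$, and so lies in $G$. Thus
$\mathbb T=\hT$. This defines $\hat\rho$, and $\hbar(\hat\rho)=2$
because a parallel $2$-form has weight $2$ for $\se$.

By (3), we may move the metric by a graded automorphism to a
$\hT_c$-invariant metric $g'$. The complex vector space of parallel
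holomorphic $2$-forms is preserved by the compact group in (3), hence
by its complexification. So $\Omega$ is parallel for $g'$.

Write $\operatorname{Re}\Omega=g'(A\,\cdot\,,\cdot)$. The endomorphism
$A$ is parallel, skew and invertible, and it anticommutes with $I$. Put
$Q=(-A^2)^{1/2}$, which is unchanged when $\Omega$ is multiplied by a
phase. Then $g'(Q\,\cdot\,,\cdot)$ and $J=Q^{-1}A$ define the required
hyperk\"ahler structure. It has the same connection as $g'$, and the
two metrics are uniformly equivalent.
\end{proof}

Let $\rho\in\grt$ be the image of $\hat\rho$. It is contracting on
$Y_0$. This is the cocharacter of Theorem \ref{unitary}.

\subsection{Rotation}

The Killing fields $I\se$, $J\se$, $K\se$ generate a local action of
$SU(2)$ on the smooth locus of $\hY$. This action preserves $r$ and
$\se$ and rotates the complex structures. It commutes with the elements
of $\hT_c$ that fix $\Omega$. The metric is incomplete, so we must show
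that the local action integrates far enough.

Let $v$ be the generator of the circle $G_c\subset G$. Its
hyperk\"ahler moment map is, up to sign,
$$
\mu=(\mu_I,\mu_J,\mu_K)=
\tfrac12\bigl(\omega_I(\se,v),\omega_J(\se,v),\omega_K(\se,v)\bigr).
$$
It is equivariant for the action of $SU(2)$ on $\RR^3$ by rotations.
The function $\mu_J+i\mu_K$ is a nonzero multiple of $b$, since both
are homogeneous and their differentials are proportional.

The fiber of $\hY\to Y_0$ over a point of $U$ is a closed $G$-orbit in
the smooth locus. So $r\to\infty$ at both ends of it. Up to a nonzero
constant, the derivative of $r^2$ along $Iv$ is $\mu_I$, and the
derivative of $\mu_I$ is $|v|^2$. Therefore:
\begin{itemize}
\item[$(*)$] on each orbit of $\RR_{>0}\subset G$ over $U$, the
function $\mu_I$ has nonzero derivative and takes both signs.
\end{itemize}

Let $P=\{b\ne0\}\subset\hY$, which is a connected manifold. For
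$y\in P$, let $O_y$ be the set of $a\in SU(2)$ such that $a\mu(y)$ is
not on the $I$-axis.

\begin{lem}\label{integrate}
The local action on $y\in P$ can be integrated along every path in
$O_y$ starting at $1$. The result $a\cdot y\in P$ depends only on the
endpoint $a$ of the path.
\end{lem}

\begin{proof}
Along a trajectory, $r$ is constant and $|b|$ is bounded below. By
statement (2), the trajectory stays in a compact subset of $P$, so it
exists for the whole path. Its endpoint depends only on the homotopy
class of the path in $O_y$.

The set $O_y$ is the complement of two fibers of the Hopf map
$a\mapsto a\mu(y)$. Its fundamental group is $\ZZ^2$, generated by the
meridians of these fibers, which we orient by the winding of $b$. The
two meridians define local isometries $m_\pm:P\to P$.

By $(*)$, there is a smooth point $y_+$ of $\hY$, lying over
$X_0\setminus\Sigma$, at which $b=0$ and $\mu_I>0$. For $y\in P$ close
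to $y_+$, the first meridian is represented by a small loop in $SU(2)$.
The local action near $y_+$ then shows that $m_+(y)=y$. A local
isometry of a connected manifold which fixes an open set is the
identity. So $m_+=\mathrm{id}$. In the same way $m_-=\mathrm{id}$.
\end{proof}

\begin{prop}\label{sigma}
There are isomorphisms $\sigma:Y^\pm\to Y^\mp$, algebraic up to complex
conjugation and covering the same map $Y_0\to Y_0$, such that:
\begin{enumerate}
\item $\sigma$ normalizes $\bT_c$, acting on its Lie algebra by $-1$ on
$i\rho$ and by $+1$ on $i\gra_\RR$;
\item $\sigma^2\in\bT_c$;
\item for some $c\ne0$, the map $\sigma$ preserves the fiber
$b^{-1}(c)\subset U$ and is isotopic to the identity on it.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathsf j\in SU(2)$ act on $\RR^3$ as the half-turn about the
$J$-axis. It lies in $O_y$ for all $y\in P$, so we may put
$\sigma(y)=\mathsf j\cdot y$. This is an antiholomorphic bijection of
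$P$ which preserves $r$ and $\se$ and reverses $I\se$. It commutes with
the elements of $\hT_c$ fixing $\Omega$. Since $\mathsf j^2=-1$, Lemma
\ref{integrate} gives $\sigma^2=\exp(\pi I\se)\in\hT_c$.

Let $f\in R$ be homogeneous for $\hat\rho$. The function
$\overline{f\circ\sigma}$ is holomorphic on $P$, and it is locally
bounded on $\hY$ by statement (2) of Theorem \ref{HK}. By normality it
extends holomorphically to $\hY$. Being homogeneous, it lies in $R$. We
get an antilinear automorphism of $R$. It takes $R_j$ to $R_{-j}$
because $\sigma$ commutes with $G_c$. This gives the maps
$Y^\pm\to Y^\mp$ and proves (1) and (2).

Take $\mu_0\ne0$ on the $J$-axis, and let $c$ be the value of $b$ on
$\mu^{-1}(\mu_0)$. By $(*)$, the quotient $\mu^{-1}(\mu_0)/G_c$ is
diffeomorphic to $b^{-1}(c)\subset U$. The one-parameter group of
rotations about the $J$-axis acts on this quotient, and it joins the
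identity to $\sigma$.
\end{proof}

\section{Proof of the main results}\label{proofmain}

\subsection{The involution}

Take $Y'=Y^-$ in Section \ref{small}, and consider
$$
\tau=\sigma^*\circ\Phi:\ H^*_{\bT}(Y,\RR)\to H^*_{\bT}(Y,\RR).
$$
This map is graded. It is semilinear for the involution $\vartheta$ of
$\grt$ which negates $\rho$ and fixes $\gra$.

\begin{lem}\label{tau}
The map $\tau$ is an involution which induces the identity on $H^*(X)$.
It satisfies
$$
(\tau\gamma_1,\tau\gamma_2)_X=\vartheta^*(\gamma_1,\gamma_2)_X,\qquad
\tau(\gamma_1\circ_q\gamma_2)=\tau\gamma_1\circ_{q^{-1}}\tau\gamma_2.
$$
\end{lem}

\begin{proof}
The map $\sigma\times\sigma$ takes the correspondence $\Phi$ to its
transpose, so $\sigma^*\Phi=\Phi^{-1}\sigma^*$. Hence
$\tau^2=(\sigma^2)^*=1$. Restriction to the fiber $b^{-1}(c)$ is an
isomorphism on ordinary cohomology. So $\tau$ induces the identity on
$H^*(X)$, by Lemma \ref{Phi} and Proposition \ref{sigma}(3).

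In particular, $\sigma$ acts trivially on $\Lambda$. Since it reverses
the orientation of curves, it identifies stable maps to $Y$ of degree
$\beta$ with the conjugates of stable maps to $Y^-$ of degree $-\beta$.
Conjugation multiplies a fundamental or virtual class of complex
dimension $m$ by $(-1)^m$. Both $Y$ and $\Mbar_{0,3}(Y,\beta)$ have
(virtual) dimension $2n+1$, so the signs cancel in the quantum product.
Thus $\sigma^*$ takes the product of $Y^-$ at $q$ to the product of $Y$
at $q^{-1}$. By Section \ref{proofrat}, $\Phi$ takes the product of $Y$
at $q$ to that of $Y^-$ at $q$. This proves the second formula, as an
identity of rational functions.

Finally, the pairing of $Y$ changes sign, and so does $\hbar$ under
$\vartheta$. This gives the first formula.
\end{proof}

For $\gamma\in\sH$ of degree $2j$, define
$$
\gamma^\dagger=(-1)^j\,\tau(\bar\gamma).
$$
This antilinear involution covers the map
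$s\rho+a\mapsto\bar s\rho-\bar a$ of $\grt$, where $a\in\gra$. It
therefore descends to $\sH_x$ for $x\in\RR\rho+i\gra_\RR$. The quantum
product is graded and defined over $\QQ$, and the pairing of $X$ has
complex degree $-2n$, which is even. Lemma \ref{tau} then gives
$$
(\gamma_1^\dagger,\gamma_2^\dagger)=\overline{(\gamma_1,\gamma_2)},
\qquad
(\gamma_1\circ_q\gamma_2)^\dagger=
\gamma_1^\dagger\circ_{1/\bar q}\gamma_2^\dagger
$$
on $\sH_x$, wherever the terms are defined. So the form
$(\gamma_1,\gamma_2^\dagger)$ is Hermitian, and part (2) of Theorem
\ref{unitary} holds.

\subsection{The Hodge--Riemann relations}

Let $\CC^*\subset\bT$ be the subgroup generated by $\rho$, and let $t$
be its equivariant parameter. We first prove positivity at the point
$x\in\RR_{>0}\rho$ where $t=1$. Consider
$$
\PP Y=(Y\setminus\pi^{-1}(0))/\CC^*\ \longrightarrow\
\PP Y_0=\Proj\CC[Y_0].
$$
The source is a projective orbifold of dimension $2n$, and the map is
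small. So $H^*(\PP Y)$ is the intersection cohomology of $\PP Y_0$,
compatibly with Hodge structures and pairings. The class $t$ is the
pullback of an ample class on $\PP Y_0$. It therefore satisfies the
hard Lefschetz theorem and the Hodge--Riemann relations on
$H^*(\PP Y)$, by \cite{Sa,dCM}.

The fiber $\pi^{-1}(0)$ has codimension at least $n+1$ in $Y$, so
$$
H^{2j}_{\CC^*}(Y)=H^{2j}(\PP Y)\qquad\text{for }j\le n.
$$
By Section \ref{leaves}, these groups have type $(j,j)$, and
$H^*_{\CC^*}(Y)$ is freely generated over $\CC[t]$ in degrees at most
$2n$. Setting $t=1$ thus gives
\begin{equation}\label{lefschetz}
\sH_x=H^{2n}(\PP Y)=\bigoplus_{j=0}^n t^{n-j}\,\mathrm{Prim}^{2j}.
\end{equation}
For a class $\delta$ of degree $4n$ we have
$t\int_Y\delta=\int_{\PP Y}\delta$. This is Kalkman's formula
\cite{Kk}; it follows by localization on the compact orbifold
$Y\sqcup\PP Y$. Since $\hbar$ is a positive multiple of $t$, the
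pairing on $\sH_x$ is a positive multiple of the intersection form of
$\PP Y$. Hence the sum \eqref{lefschetz} is orthogonal, and on real
classes in the $j$-th summand the pairing is definite of sign $(-1)^j$.

Let $F_j\subset\sH_x$ be the image of $H^{2j}_{\CC^*}(Y)$. It is the
sum of the summands in \eqref{lefschetz} with index at most $j$. The
involution $\dagger$ preserves $F_j$ and orthogonality, so it preserves
the $j$-th summand $F_j\cap F_{j-1}^\perp$. By Lemma \ref{tau}, it acts
on real classes in $F_j/F_{j-1}=H^{2j}(X)$ by $(-1)^j$. It therefore
acts on the $j$-th summand by $\gamma\mapsto(-1)^j\bar\gamma$. We
conclude that $(\gamma,\gamma^\dagger)>0$ for $\gamma\ne0$.

\subsection{Proof of Theorem \ref{unitary}}

Now let $x=s\rho+ia$, with $s>0$ and $a\in\gra_\RR$. A weight which is
nonzero on $\rho$ is nonzero on $x$. By localization to the compact
fixed locus of $\rho$, the Poincar\'e pairing is regular and
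nondegenerate at $x$. Our Hermitian forms are thus nondegenerate over
the connected set $\RR_{>0}\rho+i\gra_\RR$. They are positive at one
point, hence everywhere. This proves (1).

Let $q\in T^\vee_{\reg}$ be unitary. By (2) and the symmetry of
\eqref{qprod},
$$
(\gamma\circ_q\gamma_1,\gamma_2^\dagger)=
\bigl(\gamma_1,(\gamma^\dagger\circ_q\gamma_2)^\dagger\bigr).
$$
So multiplication by $\gamma^\dagger$ is the adjoint of multiplication
by $\gamma$. These operators commute, so all of them are normal, hence
diagonalizable. Thus $(\sH_x,\circ_q)\cong\CC^{\chi(X)}$.
Multiplication by a primitive idempotent $p$ is an orthogonal
projection. Hence $p^\dagger=p$, and
$\int_Xp=(p,p^\dagger)>0$. \qed

\subsection{Proof of Theorem \ref{main} and Corollary \ref{taut}}

By Theorem \ref{rational}, the discriminant of the trace form is the
expansion of a regular function on $\grt\times T^\vee_{\reg}$. Unitary
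points are Zariski dense in $T^\vee$, so some unitary $q$ lies in
$T^\vee_{\reg}$. By Theorem \ref{unitary}, the discriminant is nonzero
at $(\rho,q)$. This proves Theorem \ref{main}.

The equivariant Gromov--Witten classes of $X$ form a cohomological
field theory with unit over the ring of series in $q$ with coefficients
in $\CC(\grt)$. By Theorem \ref{main}, this theory is semisimple over
an algebraic closure of the fraction field. By \cite{Te}, such a theory
is obtained from its topological part by the action of an $R$-matrix.
So its classes are sums over stable graphs of polynomials in $\psi$ and
$\kappa$ classes. Any linear functional on $H^*(\Mbar_{g,m})$ that
kills the tautological classes therefore kills the coefficient of every
$q^\beta$. This proves Corollary \ref{taut}. \qed

\begin{thebibliography}{99}

\bibitem{BF} K.~Behrend and B.~Fantechi, \emph{The intrinsic normal
cone}, Invent. Math. 128 (1997).

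\bibitem{BG} G.~Bellamy and T.~Gannon, \emph{Crepant partial
resolutions of the nilpotent cone via Hamiltonian reduction},
arXiv:2608.25994.

\bibitem{BBEGZ} R.~Berman, S.~Boucksom, P.~Eyssidieux, V.~Guedj and
A.~Zeriahi, \emph{K\"ahler--Einstein metrics and the K\"ahler--Ricci
flow on log Fano varieties}, J. Reine Angew. Math. 751 (2019).

\bibitem{BPW} T.~Braden, N.~Proudfoot and B.~Webster,
\emph{Quantizations of conical symplectic resolutions I: local and
global structure}, Ast\'erisque 384 (2016).

\bibitem{BMO} A.~Braverman, D.~Maulik and A.~Okounkov, \emph{Quantum
cohomology of the Springer resolution}, Adv. Math. 227 (2011).

\bibitem{dCM} M.~de Cataldo and L.~Migliorini, \emph{The Hodge theory
of algebraic maps}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005).

\bibitem{Da} I.~Danilenko, \emph{Quantum differential equation for
slices of the affine Grassmannian}, preprint, 2022.

\bibitem{Fl} H.~Flenner, \emph{Extendability of differential forms on
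non-isolated singularities}, Invent. Math. 94 (1988).

\bibitem{Ir} H.~Iritani, \emph{Shift operators and toric mirror
theorem}, Geom. Topol. 21 (2017).

\bibitem{Ka1} D.~Kaledin, \emph{Symplectic singularities from the
Poisson point of view}, J. Reine Angew. Math. 600 (2006).

\bibitem{Ka2} D.~Kaledin, \emph{Derived equivalences by quantization},
Geom. Funct. Anal. 17 (2008).

\bibitem{Kk} J.~Kalkman, \emph{Cohomology rings of symplectic
quotients}, J. Reine Angew. Math. 458 (1995).

\bibitem{LLW} Y.-P.~Lee, H.-W.~Lin and C.-L.~Wang, \emph{Flops,
motives, and invariance of quantum rings}, Ann. of Math. 172 (2010).

\bibitem{LR} A.-M.~Li and Y.~Ruan, \emph{Symplectic surgery and
Gromov--Witten invariants of Calabi--Yau 3-folds}, Invent. Math. 145
(2001).

\bibitem{LLYZ} C.~Li, Z.~Liu, T.~Y.~Yu and C.~Zhang, \emph{Convergence
and semisimplicity of big quantum cohomology of flag varieties},
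arXiv:2610.28418.

\bibitem{MO} D.~Maulik and A.~Okounkov, \emph{Quantum groups and
quantum cohomology}, Ast\'erisque 408 (2019).

\bibitem{MS} M.~McBreen and D.~Shenfeld, \emph{Quantum cohomology of
hypertoric varieties}, Lett. Math. Phys. 103 (2013).

\bibitem{MTV} E.~Mukhin, V.~Tarasov and A.~Varchenko, \emph{The B. and
M. Shapiro conjecture in real algebraic geometry and the Bethe ansatz},
Ann. of Math. 170 (2009).

\bibitem{Na1} Y.~Namikawa, \emph{Poisson deformations of affine
symplectic varieties}, Duke Math. J. 156 (2011).

\bibitem{Na2} Y.~Namikawa, \emph{Poisson deformations and birational
geometry}, J. Math. Sci. Univ. Tokyo 22 (2015).

\bibitem{NO} Y.~Namikawa and Y.~Odaka, \emph{Canonical torus action on
symplectic singularities}, arXiv:2503.15791.

\bibitem{Od} Y.~Odaka, \emph{Symplectic singularity as hyperK\"ahler
cone}, arXiv:2610.35510.

\bibitem{Ok} A.~Okounkov, \emph{Enumerative geometry and geometric
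representation theory}, arXiv:1701.00713.

\bibitem{OP} A.~Okounkov and R.~Pandharipande, \emph{Quantum cohomology
of the Hilbert scheme of points in the plane}, Invent. Math. 179
(2010).

\bibitem{Pa} J.~Pardon, \emph{Universally counting curves in
Calabi--Yau threefolds}, arXiv:2308.02948.

\bibitem{Sa} M.~Saito, \emph{Modules de Hodge polarisables}, Publ. Res.
Inst. Math. Sci. 24 (1988).

\bibitem{Se} P.~Seidel, \emph{$\pi_1$ of symplectic automorphism groups
and invertibles in quantum homology rings}, Geom. Funct. Anal. 7
(1997).

\bibitem{Su} C.~Su, \emph{Equivariant quantum cohomology of cotangent
bundle of $G/P$}, Adv. Math. 289 (2016).

\bibitem{Te} C.~Teleman, \emph{The structure of 2D semi-simple field
theories}, Invent. Math. 188 (2012).

\bibitem{Wi} G.~Williamson, \emph{Local Hodge theory of Soergel
bimodules}, Acta Math. 217 (2016).

\bibitem{XZ} C.~Xu and Z.~Zhuang, \emph{Stable degeneration,
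non-degenerate forms, and Kaledin's conjecture}, with an appendix by
H.~Guenancia, arXiv:2606.02401.

\end{thebibliography}

\end{document}
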